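\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\uX}{\mathfrak{u}(X)}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Operator-valued antisymmetric potentials]{A regularity theory for operator-valued antisymmetric potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the regularity theorems of Rivi\`ere and Rivi\`ere--Struwe for $-\Delta u=\Omega\cdot\nabla u$ when $u$ takes values in an arbitrary Banach space. The potential is measured in operator norm, and the constants do not depend on the space. Consequently, the theorems of H\'elein and Bethuel on harmonic maps hold for every closed submanifold of a Hilbert space with bounded second fundamental form. The proof uses neither a Coulomb gauge nor singular integrals. In the appendix, we show that the corresponding strong operator condition on $\Omega$ does not imply continuity.
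\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of harmonic maps has been developed almost entirely for finite-dimensional targets, and some of its basic tools break down for operator-valued functions. For example, when $n\geq2$ the Helmholtz projection is bounded on $L_2(\R^n;Y^n)$ only if $Y$ is a UMD space (see \cite{GMS10}), which the space of skew-adjoint operators on $\ell_2$ is not. This projection is the linearization of Uhlenbeck's Coulomb gauge \cite{Uhl82}. Littlewood--Paley arguments meet a similar obstacle, since a paraproduct whose symbol takes values in the $m\times m$ contractions may have norm of order $\log m$ \cite{NPTV02,Mei06}.

The purpose of this article is to show that the regularity theorems themselves remain true in infinite dimensions. Antisymmetry allows us to cancel the one dangerous term exactly, and what is left can be estimated by positive scalar operators.

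\bigskip

Let us recall the classical results. H\'elein \cite{Hel91} proved that weakly harmonic maps from a surface into a compact manifold are smooth. In higher dimensions they may be nowhere continuous \cite{Riv95}, but stationary harmonic maps are smooth outside a closed $\mathcal H^{n-2}$-null set. This is due to Evans \cite{Eva91} for spheres and to Bethuel \cite{Bet93} in general. Rivi\`ere \cite{Riv07} identified the underlying structure as the linear system
\begin{align}\label{system}
-\Delta u=\Omega\cdot\nabla u:=\sum_{j=1}^n\Omega_j\partial_ju,
\end{align}
where $u$ is $\R^m$-valued and the matrices $\Omega_j$ are antisymmetric. He showed that for $n=2$ and $\Omega\in L_2$ every $W^{1,2}$ solution is continuous. Without antisymmetry this is false \cite{Fre73}. Rivi\`ere and Struwe \cite{RS08} treated $n\geq3$ under a small Morrey norm condition. Both proofs combine a Coulomb gauge with the Hardy space estimates of \cite{CLMS93}. See \cite{Bay26,DF26} for recent work in the finite-dimensional setting.

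\bigskip

One reason to remove the restriction on the target comes from eigenvalue optimization, which produces harmonic maps with no a priori bound on the number of coordinates \cite{KS24}. In this context Vinokurov \cite[Section 5]{Vin25} extended partial regularity to maps into the unit sphere of $\ell_2$. Petrides \cite{Pet25} obtained estimates independent of $m$ for harmonic maps from a disc into ellipsoids in $\R^m$. Using the variational gauge of \cite{Sch10}, he did the same for the planar system \eqref{system} with $\Omega$ small in Hilbert--Schmidt norm, and he proposed a regularity theory for such maps into Hilbert spaces.

To our knowledge, it has remained open whether the theorems of H\'elein, Bethuel and Rivi\`ere hold for general infinite-dimensional targets. Uniform estimates for solutions in $\R^m$ do not decide this, because a finite-dimensional projection of a solution is no longer a solution. Moreover, the potential of a harmonic map need not be Hilbert--Schmidt, or even compact. A bound on the second fundamental form controls only its operator norm.

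\bigskip

Our first result concerns the linear system. Let $X$ be a real Banach space. The role of the antisymmetric matrices is played by
$$\uX=\{S\in\B(X):\ e^{tS}\text{ is an isometry for every }t\in\R\}.$$
If $X$ is a Hilbert space, these are the bounded skew-adjoint operators. All vector-valued and operator-valued functions are assumed Bochner measurable. For a tuple $v$ of vectors or operators we write $|v|=(\sum_j\|v_j\|^2)^{1/2}$, where operators carry the \emph{operator norm}. For a ball $B\subset\R^n$ and $k=1,2$, set
$$[h]_{k,B}=\sup_{B(x,r)\subset B}r^{k-n}\int_{B(x,r)}|h|.$$

\begin{theorem}\label{thm:linear}
Let $n\geq2$ and $0<\alpha<1$. There are $\varepsilon,C>0$, depending only on $n$ and $\alpha$, with the following property. Let $X$ be any Banach space and $B\subset\R^n$ a ball. Suppose that $u\in W^{1,2}(B;X)$ and $\sigma\in L_1(B;X)$ satisfy
\begin{align}\label{inhom}
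-\Delta u=\Omega\cdot\nabla u+\sigma
\end{align}
in the sense of distributions, and assume
\begin{align}
&\text{Antisymmetry condition: }\ \Omega_j(x)\in\uX\ \text{ for all $j$ and a.e. }x;\label{skew}\\
&\text{Morrey condition: }\ [\,|\Omega|^2\,]_{2,B}\leq\varepsilon^2,\qquad[\nabla u]_{1,B}<\infty.\label{morrey}
\end{align}
Then, whenever $B(x,R)\subset B$ and $0<r\leq R$,
\begin{align}\label{decay}
[\nabla u]_{1,B(x,r)}\leq C\Big(\frac rR\Big)^\alpha[\nabla u]_{1,B(x,R)}+C[\sigma]_{2,B(x,R)}.
\end{align}
Moreover, if $\sigma=0$, then
\begin{itemize}
\item $u\in C^{\alpha}_{\mathrm{loc}}(B;X)$;
\item $u\in W^{1,p}_{\mathrm{loc}}(B;X)$ whenever $p<\frac{2-\alpha}{1-\alpha}$.
\end{itemize}
\end{theorem}

When $n=2$ and $|\Omega|\in L_2$, condition \eqref{morrey} holds on all sufficiently small discs. Under \eqref{skew}, every $W^{1,2}$ solution of \eqref{system} then belongs to $W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$. No geometric assumption on $X$, such as reflexivity or the UMD property, is needed. For $X=\R^m$ the qualitative statement goes back to \cite{Riv07,RS08}; the gain in that case is that \eqref{decay} is uniform in $m$ under an operator norm condition.

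\bigskip

We turn to harmonic maps. Let $H$ be a real Hilbert space. Let $\N\subset H$ be a smooth embedded submanifold without boundary which is closed as a subset. Its dimension and codimension may both be infinite. Let $U\subset\R^n$ be open. A map $u\in W^{1,2}(U;H)$ with values in $\N$ is \emph{weakly harmonic} if $\int\langle\nabla u,\nabla\xi\rangle=0$ for every compactly supported $\xi\in W^{1,2}\cap L_\infty$ with $\xi(x)\in T_{u(x)}\N$ a.e. It is \emph{stationary} if in addition
\begin{align}\label{stationary}
\sum_j\partial_j\big(|\nabla u|^2\delta_{jk}-2\langle\partial_ju,\partial_ku\rangle\big)=0,\qquad k=1,\dots,n.
\end{align}

\begin{theorem}\label{thm:harmonic}
Suppose that the second fundamental form of $\N$ satisfies, for some $\kappa>0$,
\begin{align}\label{curvature}
\text{Curvature condition: }\ \|\mathrm{II}_p(v,w)\|\leq\kappa\|v\|\|w\|,\qquad p\in\N,\ v,w\in T_p\N.
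\end{align}
Let $u:U\to\N$ be weakly harmonic.
\begin{itemize}
\item If $n=2$, then $u$ is smooth.
\item If $n\geq3$ and $u$ is stationary, then $u$ is smooth outside a relatively closed set of $\mathcal H^{n-2}$-measure zero.
\end{itemize}
Moreover, there are $\varepsilon_0,C>0$ depending only on $n$ such that the following holds in both cases. If $B(x,R)\subset U$ and $E:=R^{2-n}\int_{B(x,R)}|\nabla u|^2\leq\varepsilon_0\kappa^{-2}$, then $u$ is smooth in $B(x,R/2)$ and
\begin{align}\label{gradient}
\sup_{B(x,R/4)}|\nabla u|^2\leq CR^{-2}E.
\end{align}
\end{theorem}

By conformal invariance, the first assertion holds on any Riemannian surface. Condition \eqref{curvature} covers the ellipsoids $\sum_k\lambda_kx_k^2=1$ in $\ell_2$ with $0<\inf\lambda_k\leq\sup\lambda_k<\infty$. For unbounded $\lambda_k$, see Remark \ref{rem:more}. It also covers the group of unitaries of $\ell_2$ which differ from the identity by a Hilbert--Schmidt operator. At the identity of this group $\mathrm{II}(v,w)=\frac12(vw+wv)$, and $\mathrm{II}(v,\cdot)$ is not compact unless $v=0$.

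The next consequence uses Theorem \ref{thm:linear} in spaces far from Hilbert space.

\begin{corollary}\label{cor:unitary}
Let $\mathcal A$ be a unital $C^*$-algebra and $U\subset\R^2$ open. If $u\in W^{1,2}(U;\mathcal A)$ is unitary a.e. and $\Div(u^*\nabla u)=0$, then $u$ is smooth in the norm of $\mathcal A$.
\end{corollary}

To prove Theorem \ref{thm:linear}, we build a test function by solving an ordinary differential equation in the scale parameter. Antisymmetry is used only to keep its solution bounded. The paraproduct part of $\Omega\cdot\nabla u$ then telescopes, and a commutator remains. Constructing a gauge one scale at a time is an idea from Tao's work on wave maps \cite{Tao01,Tao04}. The removal of an operator-valued paraproduct by a telescoping identity, so that only pointwise norms have to be estimated, appears in the treatment of Haar multipliers and symmetric singular integrals in \cite{BP08,HLM20}. The final iteration, with an exponent below $2$, follows \cite{CWY99,RS08}.

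\bigskip

Section 2 contains the proof of Theorem \ref{thm:linear}, and Section 3 those of Theorem \ref{thm:harmonic} and Corollary \ref{cor:unitary}. In the Appendix we construct a discontinuous solution in the plane for which $\sup_{\|\xi\|=1}\int|\Omega\xi|^2$ is arbitrarily small.

\section{Antisymmetric potentials: proof of Theorem \ref{thm:linear}}

In this section and the next, the constant implied by $\lesssim$ depends only on $n$. We write $B_r=B(0,r)$. For $h\geq0$, we denote by $\av hr(x)$ the average of $h$ over $B(x,r)$, and $Mh=\sup_r\av hr$. If $\Phi\in X^*$, $S\in\B(X)$ and $v\in X$, then $\Phi S\in X^*$ is the composition and $\Phi v\in\R$ is the pairing.

\subsection{Two auxiliary results.}

The first one is the only fact about $\uX$ that we need.

\begin{lemma}\label{lem:ode}
The set $\uX$ is a closed linear subspace of $\B(X)$. Let $A:(0,1]\to\uX$ and $b:(0,1]\to X^*$ be continuous, and let $\Phi'=\Phi A+b$ with $\Phi(1)=0$. Then
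$$\|\Phi(r)\|\leq\int_r^1\|b(\rho)\|\,d\rho.$$
\end{lemma}

\begin{proof}
A norm limit of isometries is an isometry. Hence $\uX$ is closed, and it is stable under sums by the formula $e^{S+T}=\lim_k(e^{S/k}e^{T/k})^k$. It is stable under real multiples by definition. Next,
$$\Phi(r+h)=\Phi(r)e^{hA(r)}+hb(r)+o(h),$$
and $e^{hA(r)}$ is a surjective isometry. So the derivative of the locally Lipschitz function $\|\Phi\|$ is at most $\|b\|$ in absolute value a.e.
\end{proof}

The second is a scalar inequality of the type studied by Adams \cite{Ada75} and by Fefferman and Phong \cite{Fef83}. For $0<s<n$ and $h\geq0$, put
$$I_sh(x)=\int_0^\infty t^{s-1}\av ht(x)\,dt=c_{n,s}\int_{\R^n}\frac{h(y)\,dy}{|x-y|^{n-s}},\qquad M_sh=\sup_{r>0}r^s\av hr.$$
We use the inequality of Muckenhoupt and Wheeden \cite{MW74}: for every locally integrable $h\geq0$,
\begin{align}\label{MW}
\|I_sh\|_2\leq C_{n,s}\|M_sh\|_2.
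\end{align}

\begin{lemma}\label{lem:trilinear}
Let $V,W\in L_2(\R^n)$ and $g$ be nonnegative functions, and suppose that $\av gr(x)\leq N/r$ for all $x\in\R^n$ and $r>0$. Then
$$\int_{\R^n}V(x)\int_0^\infty\!\!\int_0^\infty\frac{\av W\rho(x)\av gr(x)}{r+\rho}\,d\rho\,dr\,dx\lesssim N\|V\|_2\|W\|_2.$$
\end{lemma}

\begin{proof}
Let $h=I_{3/4}g$. Since $r+\rho\geq r^{1/4}\rho^{3/4}$, the left-hand side is at most
\begin{align}\label{reduction}
\int Vh\,I_{1/4}W=\int W\,I_{1/4}(Vh)\leq\|W\|_2\|I_{1/4}(Vh)\|_2.
\end{align}
Fix a ball $B(x,r)$ and let $t\leq r$. The function $\av gt$ is bounded by $N/t$, and its average over $B(x,r)$ is at most $2^n\av g{2r}(x)\lesssim N/r$. Thus the average of its cube is $\lesssim N^3t^{-2}r^{-1}$. For $t>r$ we simply use $\av gt\leq N/t$. By Minkowski's inequality,
$$\av{h^3}r(x)^{1/3}\lesssim N\int_0^rt^{-1/4}t^{-2/3}r^{-1/3}\,dt+N\int_r^\infty t^{-5/4}\,dt=16Nr^{-1/4}.$$
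H\"older's inequality now gives $M_{1/4}(Vh)\lesssim N\big(M(V^{3/2})\big)^{2/3}$. As $M$ is bounded on $L_{4/3}$, we get $\|M_{1/4}(Vh)\|_2\lesssim N\|V\|_2$. Together with \eqref{MW} and \eqref{reduction}, this proves the lemma.
\end{proof}

\subsection{Representation of the gradient.}

Fix a radial function $\varphi\in C_c^\infty(B_1)$ with $\varphi\geq0$ and $\int\varphi=1$. Let $K(x)=-x\varphi(x)$, and put
$$\varphi_r=r^{-n}\varphi(\cdot/r),\qquad K_r=(K_{1,r},\dots,K_{n,r})=r^{-n}K(\cdot/r),\qquad u_r=\varphi_r*u.$$
Then $\partial_r\varphi_r=\Div K_r$. The field $K_r$ is odd and curl-free, so $\nabla\Div K_r=\Delta K_r$. If $f=-\Delta u$ is integrable, it follows that $\partial_r\nabla u_r=-K_r*f$. Hence
\begin{align}\label{reproducing}
\nabla u_t-\nabla u_r=\int_t^rK_\rho*f\,d\rho,\qquad0<t<r,
\end{align}
at every point $x$ such that $B(x,r)$ lies in the domain. Letting $t\to0$, we get for almost every such point
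\begin{align}\label{pointwise}
|\nabla u(x)|\lesssim\av{|\nabla u|}r(x)+\int_0^r\av{\|f\|}\rho(x)\,d\rho.
\end{align}

The main step of the proof is the following estimate at unit scale.

\begin{proposition}\label{prop:key}
Let $u\in W^{1,2}(B_5;X)$ solve \eqref{inhom} in $B_5$, where $\sigma\in L_1$, $|\Omega|\in L_2$ and \eqref{skew} holds. Let $\omega=(\int_{B_3}|\Omega|^2)^{1/2}$, and suppose that $N=[\nabla u]_{1,B_5}$ is finite. Then
$$\int_{B_1}|\nabla u-\nabla u_1|\lesssim(\omega+\omega^2)N+\int_{B_2}\|\sigma\|.$$
\end{proposition}

We keep these assumptions for the rest of the subsection, and write $f=-\Delta u\in L_1(B_5;X)$. Let $F=(F_1,\dots,F_n)$ be an $(X^*)^n$-valued simple function with $|F|\leq1_{B_1}$. Such functions norm $L_1(B_1;X^n)$, so it suffices to estimate $\int F\cdot(\nabla u-\nabla u_1)$. Put
$$V=|\Omega|1_{B_3},\qquad W=V+1_{B_1},$$
and for $0<r\leq1$ define
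$$A_r=\sum_jK_{j,r}*(1_{B_3}\Omega_j),\qquad b_r=\sum_jK_{j,r}*F_j.$$
These are smooth functions of $(r,y)\in(0,1]\times\R^n$, and
\begin{align}\label{coefficients}
\|A_r\|+\|b_r\|+r|\nabla A_r|+r|\nabla b_r|\lesssim\av Wr,\qquad\|b_r\|\lesssim1_{B_2}.
\end{align}
By \eqref{skew} and Lemma \ref{lem:ode}, $A_r(y)\in\uX$. For each $y$, let $\Phi_r(y)\in X^*$ solve
\begin{align}\label{flow}
\partial_r\Phi_r=\Phi_rA_r+b_r,\qquad\Phi_1=0.
\end{align}
Then $\Phi$ is smooth on $(0,1]\times\R^n$. Each derivative $\partial_k\Phi_r$ solves the same equation with $b_r$ replaced by $\Phi_r\partial_kA_r+\partial_kb_r$, and vanishes at $r=1$. Therefore Lemma \ref{lem:ode} and \eqref{coefficients} give, in this order,
\begin{align}\label{Phi bounds}
\|\Phi_r\|\lesssim1_{B_2},\qquad\|\partial_r\Phi_r\|\lesssim\av Wr,\qquad|\nabla\Phi_r|\lesssim\int_r^1\av W\rho\,\frac{d\rho}\rho.
\end{align}
Since $MW<\infty$ a.e., the norm limit $\Phi_0=\lim_{r\to0}\Phi_r$ exists a.e., and $\|\Phi_0\|\lesssim1_{B_2}$. Finally, define the commutator
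\begin{align}\label{commutator}
\Lambda_r(y)=\sum_j\int_{B_3}\big(\Phi_0(x)-\Phi_r(y)\big)\Omega_j(x)\,K_{j,r}(x-y)\,dx.
\end{align}
For each $0<r\leq1$ it belongs to $C_c^\infty(B_3;X^*)$.

\begin{lemma}\label{lem:rep}
We have $\int F\cdot(\nabla u-\nabla u_1)=T_1+T_2+T_3$, where
$$T_1=\int\Phi_0\,\Omega\cdot\nabla u_1,\qquad T_2=\int\Phi_0\,\sigma,\qquad T_3=\lim_{t\to0}\int_t^1\!\!\int\nabla\Lambda_r\cdot\nabla u\,dy\,dr.$$
\end{lemma}

\begin{proof}
Because $K_r$ is odd, \eqref{commutator} and \eqref{flow} yield
$$\sum_j\int\big(F_j(x)+\Phi_0(x)\Omega_j(x)\big)K_{j,r}(x-y)\,dx=\big(-b_r-\Phi_rA_r+\Lambda_r\big)(y)=\big(\Lambda_r-\partial_r\Phi_r\big)(y).$$
Apply both sides to $f(y)$ and integrate over $y\in B_3$ and $t<r<1$. For fixed $t>0$ the kernels are bounded, so Fubini's theorem applies. By \eqref{reproducing} and $\Phi_1=0$,
\begin{align}\label{telescoped}
\int_{B_2}(F+\Phi_0\Omega)\cdot(\nabla u_t-\nabla u_1)=\int\Phi_tf+\int_t^1\!\!\int\Lambda_rf\,dy\,dr.
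\end{align}
Here $\int\Lambda_rf=\int\nabla\Lambda_r\cdot\nabla u$, as one sees by mollifying $u$ and integrating by parts.

Now let $t\to0$. We have $\nabla u_t\to\nabla u$ in $L_2(B_2)$, and $F+\Phi_0\Omega\in L_2$. By dominated convergence and \eqref{inhom},
$$\int\Phi_tf\longrightarrow\int\Phi_0\,\Omega\cdot\nabla u+\int\Phi_0\,\sigma.$$
In particular, the limit defining $T_3$ exists. The absolutely convergent integral $\int\Phi_0\,\Omega\cdot\nabla u$ occurs on both sides of the limit of \eqref{telescoped}. Cancelling it gives the identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We estimate the three terms of Lemma \ref{lem:rep}.

\medskip

\noindent{\bf Estimates of $T_1$ and $T_2$.} On $B_2$ we have $|\nabla u_1|\lesssim N$. Since $\|\Phi_0\|\lesssim1_{B_2}$, we get $|T_1|\lesssim\omega N$ and $|T_2|\lesssim\int_{B_2}\|\sigma\|$.

\medskip

\noindent{\bf Estimate of $T_3$.} Put
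$$G_r(x)=\int_0^\infty\frac{\av W\rho(x)}{r+\rho}\,d\rho.$$
By \eqref{Phi bounds}, for a.e. $x$,
$$\|\Phi_0(x)-\Phi_r(x)\|\lesssim\int_0^r\av W\rho(x)\,d\rho\lesssim rG_r(x).$$
If $z\in B(x,r)$ and $\rho\geq r$, then $\av W\rho(z)\leq2^n\av W{2\rho}(x)$. So \eqref{Phi bounds} also gives $|\nabla\Phi_r|\lesssim G_r(x)$ throughout $B(x,r)$. Combining the two bounds,
$$r^{-1}\|\Phi_0(x)-\Phi_r(y)\|+|\nabla\Phi_r(y)|\lesssim G_r(x),\qquad|x-y|<r.$$
We differentiate \eqref{commutator} in $y$. The derivative falls on $\Phi_r(y)$ or on the kernel, and we obtain
$$|\nabla\Lambda_r(y)|\lesssim r^{-n}\int_{B(y,r)}V(x)G_r(x)\,dx.$$
With $g=|\nabla u|1_{B_3}$, it follows that
$$|T_3|\leq\int_0^1\!\!\int|\nabla\Lambda_r|\,g\,dy\,dr\lesssim\int V(x)\int_0^1G_r(x)\av gr(x)\,dr\,dx.$$
We claim that $\av gr\lesssim N/r$ everywhere, for all $r>0$. If $r\leq1$, this holds because a ball of radius $r$ which meets $B_3$ lies in $B_5$. If $r>1$, it holds because $\int g\lesssim N$. Lemma \ref{lem:trilinear} therefore gives
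$$|T_3|\lesssim N\|V\|_2\|W\|_2\lesssim(\omega+\omega^2)N.$$
Taking the supremum over $F$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}.}

We may take $\varepsilon\leq1$. Fix $B(x,R)\subset B$, and write $N(r)=[\nabla u]_{1,B(x,r)}$ and $S=[\sigma]_{2,B(x,R)}$. Let $0<\theta<1$ and let $B(z,\theta s)$ be any ball contained in $B(x,\theta R/6)$. Then $s\leq R/6$, so $B(z,5s)\subset B(x,R)$.

The function $v(y)=u(z+sy)$ solves \eqref{inhom} in $B_5$ with potential $s\Omega(z+sy)$ and source $s^2\sigma(z+sy)$. For these data $\omega\lesssim\varepsilon$ and $[\nabla v]_{1,B_5}\leq N(R)$. Since $|\nabla v_1|\lesssim N(R)$ on $B_1$, Proposition \ref{prop:key} gives
$$(\theta s)^{1-n}\int_{B(z,\theta s)}|\nabla u|=\theta^{1-n}\int_{B_\theta}|\nabla v|\lesssim\theta N(R)+\theta^{1-n}\big(\varepsilon N(R)+S\big).$$
Taking the supremum over these balls, we find $C_0=C_0(n)$ such that
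$$N(\theta R/6)\leq C_0(\theta+\theta^{1-n}\varepsilon)N(R)+C_0\theta^{1-n}S.$$
Choose $\theta$ with $2C_0\theta\leq(\theta/6)^\alpha$, and set $\varepsilon=\theta^n$ and $\tau=\theta/6$. Applying the last inequality at the radii $R,\tau R,\tau^2R,\dots$, we get
$$N(\tau^kR)\leq\tau^{k\alpha}N(R)+\frac{C_0\theta^{1-n}}{1-\tau^\alpha}\,S,\qquad k\geq0.$$
As $N$ is nondecreasing, \eqref{decay} follows.

\medskip

Now let $\sigma=0$, and fix a ball $B'$ whose closure lies in $B$. By \eqref{decay} there are $r_0,L>0$ such that $\av{|\nabla u|}r\leq Lr^{\alpha-1}$ on $B'$ for $r\leq r_0$. Since $\partial_ru_r=\sum_jK_{j,r}*\partial_ju$, this implies
$$\|\partial_ru_r\|+|\nabla u_r|\lesssim Lr^{\alpha-1}\quad\text{on }B'.$$
Hence $u_r$ converges uniformly to a representative of $u$, with $\|u-u_r\|\lesssim\alpha^{-1}Lr^\alpha$. Taking $r=|x-y|$ shows that $\|u(x)-u(y)\|\lesssim\alpha^{-1}L|x-y|^\alpha$ for $x,y\in B'$ with $|x-y|\leq r_0$.

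For the last assertion we use Hedberg's argument \cite{Hed72}. Let $m=M(1_B\|\Delta u\|)$, which lies in weak $L_1$. By \eqref{pointwise}, almost everywhere in $B'$,
$$|\nabla u|\lesssim Lr^{\alpha-1}+rm\qquad\text{for all }r\leq r_0.$$
The choice $r=r_0(1+m)^{-1/(2-\alpha)}$ bounds $|\nabla u|$ by a constant multiple of $(1+m)^{(1-\alpha)/(2-\alpha)}$. This function belongs to $L_p(B')$ for $p<\frac{2-\alpha}{1-\alpha}$. \qed

\section{Harmonic maps: proof of Theorem \ref{thm:harmonic}}

We first put the harmonic map equation into Rivi\`ere's form, using projections in place of a normal frame.

\subsection{Representation of the equation.}

For $p\in\N$, let $\Pi(p)$ be the orthogonal projection onto $T_p\N$. The map $\Pi:\N\to\B(H)$ is smooth, and near each point it extends smoothly to an open subset of $H$. For $v\in T_p\N$, the operator $d\Pi_p(v)$ is self-adjoint and interchanges the tangent and normal spaces. On $T_p\N$ it equals $\mathrm{II}_p(v,\cdot)$. Thus \eqref{curvature} says that $\|d\Pi_p(v)\|\leq\kappa\|v\|$.

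\begin{lemma}\label{lem:potential}
A weakly harmonic map $u:U\to\N$ satisfies
\begin{align}\label{harmonic}
-\Delta u=-\sum_jd\Pi_u(\partial_ju)\,\partial_ju=\Omega\cdot\nabla u,
\end{align}
where each $\Omega_j$ is skew-adjoint and $|\Omega|\leq\kappa|\nabla u|$.
\end{lemma}

\begin{proof}
Let $P=\Pi\circ u$. On almost every segment in $U$ parallel to a coordinate axis, $u$ agrees a.e. with an absolutely continuous curve. This curve lies in $\N$ because $\N$ is closed. The chain rule along such curves shows that $P\partial_ju=\partial_ju$ and that $P\in W^{1,2}_{\mathrm{loc}}(U;\B(H))$, with
$$\partial_jP=d\Pi_u(\partial_ju),\qquad\|\partial_jP\|\leq\kappa\|\partial_ju\|.$$
These operator-valued functions are Bochner measurable, being continuous functions of $(u,\partial_ju)$.

For $\psi\in C_c^\infty(U;H)$, the field $\xi=P\psi$ is admissible in the definition of a weakly harmonic map. This gives
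$$\int\langle\nabla u,\nabla\psi\rangle=-\sum_j\int\langle(\partial_jP)\partial_ju,\psi\rangle,$$
which is the first equality in \eqref{harmonic}. Differentiating $P^2=P$, we get $\partial_jP=P\partial_jP+(\partial_jP)P$, and hence $P(\partial_jP)P=0$. Set
$$\Omega_j=P\partial_jP-(\partial_jP)P=(2P-1)\partial_jP.$$
The first expression shows that $\Omega_j$ is skew-adjoint and that $\Omega_j\partial_ju=-(\partial_jP)\partial_ju$. The second shows that $\|\Omega_j\|=\|\partial_jP\|$.
\end{proof}

The passage from higher integrability to smoothness works in every Banach space.

\begin{lemma}\label{lem:bootstrap}
Let $\Gamma$ be a smooth map from an open set $O\subset X$ to the bounded bilinear maps $X\times X\to X$. Let $u:U\to O$ be continuous and belong to $W^{1,p}_{\mathrm{loc}}$ for some $2n<p<\infty$. If $-\Delta u=\sum_j\Gamma(u)(\partial_ju,\partial_ju)$, then $u$ is smooth.
\end{lemma}

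\begin{proof}
We use the interior estimates for $\Delta$ from $L_q$ to $C^{1,1-n/q}$, where $q>n$, and from $C^{k,\beta}$ to $C^{k+2,\beta}$. They remain valid for continuous $X$-valued functions. Indeed, apply the scalar estimates to $\xi\circ u_t$ and take the supremum over the unit ball of $X^*$. This bounds the H\"older norms of the mollifications $u_t$ uniformly in $t$. Since $u_t\to u$ locally uniformly, interpolation gives convergence of the derivatives, and the bounds pass to $u$.

Here $\Delta u\in L_{p/2,\mathrm{loc}}$, so $u\in C^{1,\beta}_{\mathrm{loc}}$ with $\beta=1-2n/p$. If $u\in C^{k,\beta}_{\mathrm{loc}}$ with $k\geq1$, the equation gives $\Delta u\in C^{k-1,\beta}_{\mathrm{loc}}$, and so $u\in C^{k+1,\beta}_{\mathrm{loc}}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:harmonic}.}

We begin with the small energy statement. By scaling, assume that $B(x,R)=B_1$. The quantity $r^{2-n}\int_{B(z,r)}|\nabla u|^2$ is nondecreasing in $r$. For $n=2$ this is obvious. For $n\geq3$ it is the usual monotonicity formula, obtained by testing \eqref{stationary} with radial vector fields. That argument involves only the integrable positive semidefinite matrix $(\langle\partial_ju,\partial_ku\rangle)_{j,k}$, so the target plays no role. By monotonicity and the Cauchy--Schwarz inequality,
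$$[\,|\nabla u|^2\,]_{2,B_{1/2}}\leq2^{n-2}E,\qquad N:=[\nabla u]_{1,B_{1/2}}\lesssim E^{1/2}.$$
The potential in Lemma \ref{lem:potential} thus satisfies $[\,|\Omega|^2\,]_{2,B_{1/2}}\leq2^{n-2}\varepsilon_0$. For $\varepsilon_0$ small, Theorem \ref{thm:linear} applies with $\alpha=1-\frac1{2n}$. It shows that $u$ is continuous in $B_{1/2}$ and belongs to $W^{1,p}_{\mathrm{loc}}(B_{1/2};H)$ for $p<2n+1$. Applying Lemma \ref{lem:bootstrap} near each point, with a local extension of $\Pi$, we conclude that $u$ is smooth in $B_{1/2}$.

\medskip

For \eqref{gradient} we use a weighted maximum, as in \cite{Sch84}. Let $d(y)=\frac38-|y|$, and let $L$ be the maximum of $d|\nabla u|$ on $\{|y|\leq\frac38\}$, attained at $y_0$. We may assume $L>0$. If $r=\tau d(y_0)$ with $0<\tau\leq\frac12$, then $|\nabla u|\leq2|\nabla u(y_0)|$ on $B(y_0,r)$. Also $\|\Delta u\|\leq\kappa|\nabla u|^2$, and \eqref{pointwise} holds at every point for smooth maps. Hence there is $C_1=C_1(n)$ such that
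$$L\leq C_1\big(N/\tau+\tau\kappa L^2\big).$$
Taking $\tau=\min\{\frac12,(2C_1\kappa L)^{-1}\}$, we get
$$L\leq\max\{4C_1N,\ 4C_1^2\kappa NL\}.$$
Since $\kappa N\lesssim\varepsilon_0^{1/2}$, we have $4C_1^2\kappa N<1$ for $\varepsilon_0$ small. Then $L\leq4C_1N\lesssim E^{1/2}$, which gives \eqref{gradient}.

\medskip

Let $\Sigma$ be the set of points of $U$ near which $u$ is not smooth. It is relatively closed. By what we have just proved,
$$\Sigma\subset\Big\{x\in U:\ \liminf_{r\to0}r^{2-n}\int_{B(x,r)}|\nabla u|^2\geq\varepsilon_0\kappa^{-2}\Big\}.$$
Since $|\nabla u|^2$ is integrable, the set on the right is empty when $n=2$. When $n\geq3$ it has $\mathcal H^{n-2}$-measure zero, for the same reason; see \cite[Section 2.4.3]{EG92}. \qed

\begin{proof}[Proof of Corollary \ref{cor:unitary}]
Regard $X=\mathcal A$ as a real Banach space. The field $u^*\nabla u$ is divergence-free and square integrable. The product rule, justified by mollifying the first factor, gives
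$$\Delta u=\Div\big(u\,(u^*\nabla u)\big)=\sum_j(\partial_ju)\,u^*\,\partial_ju.$$
Since $uu^*=1$, the element $a_j=-(\partial_ju)u^*$ is skew-adjoint, so $e^{ta_j}$ is unitary. Left multiplication by $a_j$ therefore belongs to $\uX$, and its norm is $\|\partial_ju\|$. By Theorem \ref{thm:linear} on small discs, $u$ is continuous and lies in $W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$. Now apply Lemma \ref{lem:bootstrap} with $\Gamma(a)(v,w)=-va^*w$.
\end{proof}

For $v,w\in H$, let $v\wedge w$ denote the skew-adjoint operator $\xi\mapsto\langle w,\xi\rangle v-\langle v,\xi\rangle w$.

\begin{remark}\label{rem:more}
Let $n=2$.

(i). Suppose that $u,\nu\in W^{1,2}(U;H)$ satisfy $\|\nu\|=1$, $\nu\perp\partial_ju$ and $-\Delta u=\langle\nabla u,\nabla\nu\rangle\nu$. Then \eqref{system} holds with $\Omega_j=\nu\wedge\partial_j\nu$, so $u\in W^{1,p}_{\mathrm{loc}}$ for all $p<\infty$. This covers weak solutions with values in an ellipsoid of $\ell_2$ with unbounded $\lambda_k$, provided that the unit normal along $u$ has finite energy. The energy of the normal is the quantity used in \cite{Pet25} for finite-dimensional ellipsoids of arbitrary elongation.

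(ii). Add to the right-hand side of \eqref{harmonic} a term $Z(u)(\partial_1u,\partial_2u)$, where $Z$ is a bounded continuous field of bilinear maps and $\langle Z(p)(v,w),\xi\rangle$ is alternating in $v,w,\xi$. The operator $Z(u)(\partial_1u,\cdot)$ is skew-adjoint, so $W^{1,2}$ solutions with values in $\N$ are again locally H\"older continuous. These are the infinite-dimensional versions of the conformally invariant systems in \cite{Riv07}.
\end{remark}

\section{Appendix}

For Hilbert space valued maps in the plane, it is natural to ask whether $|\Omega|\in L_2$ can be replaced by a uniform bound on $\int|\Omega\xi|^2$ over constant unit vectors $\xi$. We show that it cannot, even when this bound is small.

\begin{theorem}\label{thm:example}
For every $\varepsilon>0$ there are a disc $B\subset\R^2$ centered at $0$, a bounded map $u\in W^{1,2}(B;\ell_2)$ and skew-adjoint potentials $\Omega_1,\Omega_2$ such that $\Omega\cdot\nabla u\in L_1$, \eqref{system} holds in $B$, and
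\begin{align}\label{strong}
\int_B|\Omega\xi|^2\leq\varepsilon\|\xi\|^2\qquad\text{for all }\xi\in\ell_2,
\end{align}
but $u$ has no continuous representative. Moreover, $|\Omega|$ belongs to the Lorentz space $L_{2,q}(B)$ for every $q>2$.
\end{theorem}

\begin{proof}
We identify $\ell_2$ with $L_2(\R;\R^3)$. Fix a real function $h\in C_c^\infty(0,1)$ with $\|h\|_2=1$, and let $c=\|h'\|_2^2$. Let $\lambda\geq2$; the implied constants below depend only on $h$. Write $x=e^{-t}(\cos\vartheta,\sin\vartheta)$, and let $B=B(0,e^{-\lambda^2})$, so that $t>\lambda^2$. With $h_t=h(\cdot-\lambda\log t)$, define
$$u=h_t\cdot\big(\lambda t^{-3/2}\cos\vartheta,\ \lambda t^{-3/2}\sin\vartheta,\ 1\big).$$
This map is bounded and smooth on $B\setminus\{0\}$. As $x\to0$, it tends weakly to $0$ while its norm tends to $1$. So it has no continuous representative.

Put $a=\partial_tu$, $b=\partial_\vartheta u$ and $f=-(\partial_t^2+\partial_\vartheta^2)u$. Then $a\perp b$. Since $h\perp h'$,
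$$\|a\|^2=c\lambda^2t^{-2}+\lambda^2\big(\tfrac94+c\lambda^2\big)t^{-5},\qquad\|b\|^2=\lambda^2t^{-3}.$$
As $t>\lambda^2$, the norm of $a$ is comparable to $\lambda/t$, and
$$\|f\|\lesssim\lambda^2t^{-2}+\lambda t^{-3/2}\lesssim\lambda t^{-3/2}.$$
Because $\langle a,b\rangle=0$ identically, we have $\langle f,a\rangle=\frac12\partial_t(\|b\|^2-\|a\|^2)$, and so $|\langle f,a\rangle|\lesssim\lambda^2t^{-3}$. The component $f_0=\|a\|^{-2}\langle f,a\rangle a$ of $f$ along $a$ therefore satisfies $\|f_0\|\lesssim\lambda t^{-2}$. Define
$$\Omega_t=\frac{(f-f_0)\wedge a}{\|a\|^2},\qquad\Omega_\vartheta=\frac{f_0\wedge b}{\|b\|^2}.$$
Since $f-f_0\perp a$ and $f_0\perp b$, we obtain
$$\Omega_ta+\Omega_\vartheta b=f,\qquad\|\Omega_t\|+\|\Omega_\vartheta\|\lesssim t^{-1/2}.$$

Let $\Omega_1,\Omega_2$ be the Cartesian components of the form $\Omega_t\,dt+\Omega_\vartheta\,d\vartheta$. The coordinates $(t,\vartheta)$ are conformal, so \eqref{system} holds in $B\setminus\{0\}$, and
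$$\int_B\big(|\nabla u|^2+\|\Omega\cdot\nabla u\|\big)\lesssim\int_{\lambda^2}^\infty\big(\lambda^2t^{-2}+\lambda t^{-3/2}\big)\,dt<\infty.$$
Choose smooth cutoffs $0\leq\chi_k\leq1$ which vanish near $0$, tend to $1$ elsewhere, and satisfy $\|\nabla\chi_k\|_2\to0$. Multiplying test functions by $\chi_k$, we see that $u\in W^{1,2}(B;\ell_2)$ and that \eqref{system} holds in all of $B$. Also $|\Omega(x)|\lesssim|x|^{-1}(\log\frac1{|x|})^{-1/2}$, and this function is in $L_{2,q}(B)$ for $q>2$.

It remains to check \eqref{strong}. As functions on $\R$, the vectors $a,b,f$ are supported in $J_t=\lambda\log t+(0,1)$. Hence $\Omega_t\xi$ and $\Omega_\vartheta\xi$ depend only on the restriction of $\xi$ to $J_t$. For each $s\in\R$, the set $\{t:s\in J_t\}$ has measure at most $1/\lambda$ with respect to $dt/t$. Therefore
$$\int_B|\Omega\xi|^2\lesssim\int_{\lambda^2}^\infty\int_{J_t}|\xi(s)|^2\,ds\,\frac{dt}t\leq\frac{\|\xi\|^2}\lambda,$$
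and \eqref{strong} follows for $\lambda$ large.
\end{proof}

\end{document}
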